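\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal circle packings of the hyperbolic plane]{Optimal circle packings of the hyperbolic plane and the Euclidean algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

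\begin{abstract}
We bound the density of circle packings of large radius $r$ in the hyperbolic plane by means of a nonlinear Euclidean algorithm. The bound is attained whenever the algorithm stops soon enough. This determines the optimal density exactly at exponentially many radii between any two consecutive classical ones, and up to $O(e^{-2r})$ at every radius. We also prove that the linear programming bound for the hyperbolic plane is asymptotically sharp.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hyperbolic circle packings}
Following Bowen and Radin \cite{BR1,BR2}, the \emph{optimal packing density} of $\Hy^2$ at radius $r$ is
\[
\triangle(r,\Hy^2)\coloneqq 2\pi(\cosh r-1)\,\sup_\Lambda i(\Lambda).
\]
Here $\Lambda$ runs over the stationary point processes whose points are at least $2r$ apart, and $i(\Lambda)$ is the intensity. See \cite[Section 4]{W} for the relation to densities of individual packings.

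Let $\alpha$ be the angle of the equilateral triangle of side $2r$, so that $2\sin(\alpha/2)\cosh r=1$. Put $p=p(r)\coloneqq2\pi/\alpha$. Then $p\sim\pi e^r$ as $r\to\infty$. The triangle bound of Fejes T\'oth \cite{FT} from 1953 gives
\begin{equation}\label{e:FT}
\triangle(r,\Hy^2)\le\frac{6(\cosh r-1)}{p-6}.
\end{equation}
At the \emph{tight radii} $r_m$, defined by $p(r_m)=m$ for integers $m\geq7$, equality is attained by the regular triangulation of degree $m$.

To our knowledge these are the only radii at which $\triangle(r,\Hy^2)$ has been determined; see the recent account in \cite[Section 1]{BMP}. Bowen \cite{B} proved that $\triangle(r,\Hy^2)$ is continuous in $r$ and is approached by periodic packings. By \cite{BR1}, a periodic packing attains it for only countably many $r$.

\subsection{The optimal density at large radii}
We replace $p$ in \eqref{e:FT} by a number $d(r)$ built from rhombi. Define $g=g_r:[0,1]\to[0,1]$ by
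\begin{equation}\label{e:g}
\tan\frac{(1+g(t))\alpha}{2}\,\tan\frac{(2-t)\alpha}{2}=\tan\frac\alpha2\,\tan\alpha .
\end{equation}
This says that $(2-t)\alpha$ and $(1+g(t))\alpha$ are the angles of a rhombus of side $2r$. For $x,y\in(0,1)$ define $\varrho(x,y)$ by the following deformation of the subtractive Euclidean algorithm:
\begin{equation}\label{e:euclid}
\begin{aligned}
\varrho(x,y)&=1+\varrho\bigl(x-g(y),y\bigr)&&\text{if }x>g(y),\\
\varrho(x,y)&=1&&\text{if }x=g(y),\\
\varrho(x,y)^{-1}&=1+\varrho\bigl(x,y-g^{-1}(x)\bigr)^{-1}&&\text{if }x<g(y).
\end{aligned}
\end{equation}
Neither the first nor the third rule can apply infinitely often in a row. So \eqref{e:euclid} defines $\varrho(x,y)\in(0,\infty)$ as a continued fraction, which is finite exactly if the algorithm stops. If $g$ were the identity, we would get $x/y$.

Write $p=m+\gamma$ with $m\in\Z$ and $0\le\gamma<1$. We set $d(r)\coloneqq m$ if $\gamma=0$, and otherwise
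\[
d(r)\coloneqq m+\frac{\varrho(\gamma,1-\gamma)}{1+\varrho(\gamma,1-\gamma)}.
\]
Call a rational number $d$ \emph{admissible} if it is an integer, or if the partial quotients of its fractional part have sum at most $\lfloor d\rfloor/8$. Let $d^+(r)$ be the least admissible number that is at least $d(r)$.

\begin{mainthm}\label{t:main}
For all sufficiently large $r$ we have
\[
\frac{6(\cosh r-1)}{d^+(r)-6}\le\triangle(r,\Hy^2)\le\frac{6(\cosh r-1)}{d(r)-6}.
\]
If $d(r)$ is admissible, then the two sides agree, and the vertices of a periodic tiling by equilateral triangles and rhombi of side $2r$ are the centers of an optimal packing.
\end{mainthm}

\begin{remark}
\begin{enumerate}[(i)]
\item The function $d$ is continuous (Lemma \ref{l:cont}), so every large admissible number is one of its values. Hence Theorem \ref{t:main} solves the packing problem at no fewer than $2^{\lfloor m/8\rfloor-1}-1$ radii strictly between $r_m$ and $r_{m+1}$.
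\item Every fraction in $[m,m+1]$ with denominator at most $m/8$ is admissible. So the two bounds differ by $O(e^{-2r})$ for all $r$.
\item We do not obtain the exact value when $d(r)$ is not admissible, and we have not computed how large $r$ has to be.
\item The closest earlier work we know concerns the sphere. There Robinson \cite{R} improved the triangle bound by exploiting that $\alpha$ need not divide $2\pi$, and proved that the snub cube is optimal.
\end{enumerate}
\end{remark}

\begin{example}
If $d(r)=m+\frac12$, then the tiling in Theorem \ref{t:main} has $m-1$ triangles and one square at each vertex. Along these radii $\gamma\to\sqrt2-1$, and
\[
\triangle(r,\Hy^2)=\frac3\pi\Bigl(1-\frac{2\pi-6+(\frac32-\sqrt2)+o(1)}{m}\Bigr).
\]
At $r_m$ the term $\frac32-\sqrt2$ is absent. Thus the optimal density is not eventually monotone in $r$, and the error in \eqref{e:FT} can be of order $e^{-r}$.
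\end{example}

\subsection{The linear programming bound}
Fix $x_0\in\Hy^2$. For a radial function $f$ let $\widehat f(\lambda)$ be its spherical transform, normalized by $\widehat f(i/2)=\int f$. A real radial $L^1$-Schwartz function $f$, for instance a smooth one of compact support, is a \emph{witness function} if
\begin{enumerate}[(W1)]
\item $f\le0$ at distance at least $2r$ from $x_0$,
\item $\widehat f\ge0$ on $\R\cup i[-\frac12,\frac12]$ and $\widehat f(i/2)>0$.
\end{enumerate}
Confirming a conjecture of Cohn and Zhao \cite{CZ}, Wackenhuth \cite{W} proved that
\begin{equation}\label{e:LP}
\triangle(r,\Hy^2)\le\LP(r)\coloneqq2\pi(\cosh r-1)\inf_f\frac{f(x_0)}{\widehat f(i/2)},
\end{equation}
where $f$ runs over the witness functions. The Euclidean bound of Cohn and Elkies \cite{CE} is sharp in dimensions $1$, $2$, $8$ and $24$ \cite{CE,O,V,CKMRV}. Our second result is a hyperbolic counterpart.

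\begin{mainthm}\label{t:lp}
We have $\displaystyle\lim_{r\to\infty}\LP(r)=\frac3\pi=\lim_{r\to\infty}\triangle(r,\Hy^2)$.
\end{mainthm}

\subsection{Methods and proof}
By Gauss--Bonnet, maximizing the density on a closed surface amounts to minimizing the mean degree of a Delaunay triangulation. An edge longer than $2r$ takes angle away from its endpoints and gives a smaller amount to the two opposite vertices. We show that the interaction between neighboring long edges never improves the rate of exchange $g$. This leaves a transport problem with convex gain, which we solve by an exchange argument. If the algorithm stops, the solution is a finite tree, and if its degrees are small enough, this tree can be built into an orbifold. The normalized side lengths that we use tend to the lambda lengths of Penner \cite{P}.

For Theorem \ref{t:lp} we use the contour integrals of Viazovska \cite{V} to obtain a function $F$ vanishing at the positive integers. It is a Fourier eigenfunction on $\R^4$ of the kind studied in \cite{FGH}. The new points are a sign property of its Mellin transform on a vertical line, and the fact that multiplying this transform by $\zeta^2$ produces the limiting shape of optimal witness functions. A related connection between such eigenfunctions and $\zeta$ appears in \cite{BRS}.

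\subsection{Organization of the article}
Section \ref{s:background} collects properties of $g$ and $d$ and reduces the problem to closed surfaces. Section \ref{s:networks} solves the transport problem, and Section \ref{s:triangles} contains the inequality for a single triangle. Theorem \ref{t:main} is proved in Section \ref{s:density} and Theorem \ref{t:lp} in Section \ref{s:lp}.

\section{Background on rhombi and periodic packings}\label{s:background}

From now on $r$ is larger than a suitable absolute constant.

\subsection{The gain function}
Set $\kappa\coloneqq1/(2\cos\alpha)\in(\frac12,1)$, and let $t_*$ be the solution of $t_*+g(t_*)=1$.

\begin{lemma}\label{l:g}
\begin{enumerate}[(i)]
\item The map $g$ is an increasing convex bijection with $g'(0)=\kappa$. In particular it is superadditive, and $\kappa t\le g(t)\le t$.
\item We have $g(1-g(t))=1-t$, and $g'\le1$ on $[0,t_*]$.
\item If $0\le\xi\le\tau\le t\le t_*$, then $g(\tau)-g(\xi)-g(\tau-\xi)\le\frac12(t-g(t))$.
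\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{e:g} gives $g'(t)=\sin((1+g(t))\alpha)/\sin((2-t)\alpha)$, which is positive and increasing. This proves (i). The identity in (ii) exchanges the two factors in \eqref{e:g}, and differentiating it at $t_*$ gives $g'(t_*)=1$.

By convexity, the left side of (iii) is at most $g(\tau)-2g(\tau/2)$. As $r\to\infty$ we have $g(t)\to t/(2-t)$ in $C^1[0,1]$, so $t_*\to2-\sqrt2<0.6$. Uniformly for $0<\tau\le0.6$,
\[
\frac{g(\tau)-2g(\tau/2)}{\tau-g(\tau)}\longrightarrow\frac{\tau}{(1-\tau)(4-\tau)}<0.45 .
\]
Finally $\tau-g(\tau)\le t-g(t)$ by (ii).
\end{proof}

\begin{lemma}\label{l:cont}
The function $d$ is continuous.
\end{lemma}

\begin{proof}
Since $t/2\le g(t)\le t$, a small value of $x/y$ forces a long run of the third rule in \eqref{e:euclid}, and a large value forces a long run of the first. Hence $\varrho\to0$ as $x/y\to0$ and $\varrho\to\infty$ as $x/y\to\infty$, uniformly in $r$. This gives continuity at the tight radii.

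It also shows that $\varrho$ is continuous in $(r,x,y)$ at every point with $x=g(y)$. By induction it is continuous wherever the algorithm stops. If the algorithm does not stop, then any finite initial sequence of rules is locally constant, and a long one determines $\varrho$ up to a small error.
\end{proof}

\subsection{Reduction to closed surfaces}
The next proposition is a variant of the theorem of Bowen \cite{B}. We derive it from the fact that closed surface groups have property MD of Kechris: each of their measure preserving actions on a standard nonatomic probability space is a weak limit of actions that factor through finite groups. See Bowen and Tucker-Drob \cite[Sections 1 and 2]{BT}.

\begin{proposition}\label{p:closed}
Let $\Lambda$ be a stationary $2r$-separated point process, let $r'<r$ and let $\eta>0$. Then there is a $2r'$-separated set of intensity at least $i(\Lambda)-\eta$ which is invariant under a torsion-free cocompact lattice.
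\end{proposition}

\begin{proof}
Fix such a lattice $\Gamma$. Cut a bounded fundamental domain into finitely many Borel cells of diameter less than $r-r'$, mark a point in each, and extend this equivariantly. Move every point of $\Lambda$ to the marked point of its cell. The resulting set is $2r'$-separated, and its law is an invariant measure on $A^\Gamma$ for a finite alphabet $A$.

By property MD this measure is a weak limit of finitely supported invariant measures. In the corresponding periodic sets, delete all points that are closer than $2r'$ to another point. This is a local rule, so the expected number of deletions per fundamental domain tends to $0$. One of the periodic sets therefore has the required intensity.
\end{proof}

\begin{remark}
By \cite{BT}, groups of closed fibered hyperbolic $3$-manifolds also have property MD, so the proposition holds in $\Hy^3$. The optimal intensity is monotone in $r$. Hence periodic packings of radius $r$ approach $\triangle(r,\Hy^3)$ for all but countably many $r$. We will not use this.
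\end{remark}

\section{Networks with convex gain}\label{s:networks}

In this section we fix $\gamma\in(0,1)$ and solve the transport problem behind Theorem \ref{t:main}.

\begin{definition}
A \emph{network} consists of a finite nonempty set $V$, labels $j:V\to\Z$, and finitely many arrows between elements of $V$, each with a \emph{size} $t\in(0,1]$. Loops and parallel arrows are allowed. An arrow of size $t$ takes $t$ from its tail and delivers $g(t)$ to its head. We require
\begin{equation}\label{e:balance}
j(v)+\sum_{\text{arrows into }v}g(t)-\sum_{\text{arrows out of }v}t\ \ge\ \gamma\qquad(v\in V).
\end{equation}
\end{definition}

\begin{theorem}\label{t:network}
The mean label of a network is at least $\varrho/(1+\varrho)$, where $\varrho=\varrho(\gamma,1-\gamma)$.
\end{theorem}

For $x,y\in(0,1)$, an \emph{$(x,y)$-system} consists of $S$ senders, $R\ge1$ receivers and finitely many arrows from senders to receivers. Each sender gives away at most its \emph{capacity} $y$, and each receiver obtains at least its \emph{demand} $x$. Theorem \ref{t:network} follows at once from Lemmas \ref{l:normal} and \ref{l:exchange} below. Arrows of size $0$ are always discarded.

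\subsection{A normal form}

\begin{lemma}\label{l:normal}
If a network has $J\coloneqq\sum_vj(v)<|V|$, then there is a $(\gamma,1-\gamma)$-system with $S=J$ and $R=|V|-J$.
\end{lemma}

\begin{proof}
To \emph{move a unit} from $v$ to $w$ means to lower $j(v)$ and raise $j(w)$ by $1$. Given an arrow $v\to w$ of size $t>t_*$, move a unit from $v$ to $w$ and replace the arrow by an arrow $w\to v$ of size $1-g(t)<t_*$. By Lemma \ref{l:g}(ii) the left sides of \eqref{e:balance} do not change.

So there are networks on $V$ with label sum $J$ and all sizes at most $t_*$. Among them, first minimize $\sum j(v)^2$ and then, with the labels fixed, the total size. The second minimum exists by compactness. Indeed, parallel arrows may be merged as long as their sizes add up to at most $t_*$, which bounds the number of arrows along a minimizing sequence.

\emph{No vertex has both incoming and outgoing arrows.} There are no loops, since they could be deleted. Suppose that $u\to v$ has size $t_1$ and $v\to w$ has size $t_2$. If $g(t_1)\ge t_2$, replace them by $u\to w$ of size $t_2$ and $u\to v$ of size $t_1-t_2$. Otherwise replace them by $u\to w$ of size $t_1$ and $v\to w$ of size $t_2-g(t_1)$. In both cases \eqref{e:balance} survives because $g'\le1$ on $[0,t_*]$, and the total size drops.

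It follows that a vertex with $j\le0$ has incoming arrows and no outgoing ones. A vertex with $j\ge1$ has no incoming arrows, since they could be deleted.

\emph{No label is negative.} Suppose that $j(w)\le-1$, and let $v\to w$ be a largest arrow into $w$, of size $t$. Delete it and move a unit from $v$ to $w$. Then $v$ has lost $1-t$ and $w$ has gained $1-g(t)$. The remaining arrows into $w$ deliver at least $1-g(t)\ge1-t$. Redirect them to $v$ one at a time until $v$ has obtained exactly $1-t$, cutting the last one in two if necessary. By Lemma \ref{l:g}(iii) the cut wastes at most $t-g(t)$, so $w$ gives up at most $1-g(t)$. We get a network with smaller $\sum j^2$, a contradiction.

\emph{No label exceeds $1$.} Suppose that $j(v)\ge2$. If $v$ has no arrows, move a unit from $v$ to a vertex of label $0$, which exists because $J<|V|$. Otherwise let $v\to w$ be a largest arrow out of $v$, of size $t$. Delete it and move a unit from $v$ to $w$. As before, $v$ has lost $1-t$ and $w$ has gained $(1-t)+(t-g(t))$.

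Transfer the tails of the other arrows of $v$ to $w$, one at a time, until $v$ has saved $1-t$ or has no arrows left. In the latter case \eqref{e:balance} holds at $v$ because its label is still positive. Of the last arrow, of size $\tau\le t$, it may be that only a part $\xi$ has to be transferred. Then $v$ keeps an arrow of size $\tau-\xi$, and $w$ sends an arrow of size $\min(\tau,\xi+t-g(t))$ to the same head. By $g'\ge\frac12$ and Lemma \ref{l:g}(iii), this head still obtains at least $g(\tau)$. In all cases $\sum j^2$ has decreased, a contradiction.

The vertices of label $1$ are now the senders, and those of label $0$ are the receivers.
\end{proof}

\subsection{The exchange argument}

\begin{lemma}\label{l:exchange}
Every $(x,y)$-system satisfies $S/R\ge\varrho(x,y)$.
\end{lemma}

\begin{proof}
Take a counterexample with $S+R$ minimal over all $(x,y)$. By superadditivity we may merge parallel arrows, and we do so before each step below.

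\emph{Case 1: $x\ge g(y)$.} Let $w$ be a receiver of demand $x$. We show that one sender can be removed if the demand of $w$ is lowered by $g(y)$.

Let $v\to w$ be a largest arrow into $w$, of size $t$, and let $s_1,\dots,s_k$ be the sizes of the other arrows of $v$. Remove $v$. For each $i$, redirect arrows from $w$ to the head of the $i$-th arrow until that head has recovered exactly $g(s_i)$. This requires at most one cut, of an arrow of size $\tau\le t$ into a redirected part $\xi\le s_i$ and a part $\tau-\xi$. The function $g(a+b)-g(a)-g(b)$ increases in both variables. So this step costs $w$ at most
\[
g(s_i)+\bigl(g(s_i+t)-g(s_i)-g(t)\bigr)=g(s_i+t)-g(t).
\]
By convexity and $t+\sum s_i\le y$, these costs add up to at most $g(y)-g(t)$. The other arrows into $w$ delivered at least $x-g(t)\ge g(y)-g(t)$, so they do not run out. In total $w$ has lost at most $g(y)$.

Doing this once for every receiver shows $S\ge R$, which settles the case $x=g(y)$. If $x>g(y)$, we have obtained an $(x-g(y),y)$-system with $S-R$ senders and $R$ receivers. By \eqref{e:euclid} it is a smaller counterexample.

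\emph{Case 2: $x<g(y)$.} Here $\varrho(x,y)<1$, so $S<R$. Let $v$ be a sender of capacity $y$. We show that its capacity can be lowered by $g^{-1}(x)$ if one receiver is removed.

Shrink the arrows so that every receiver obtains exactly $x$. If $v$ has no arrows, remove any receiver. Otherwise let $v\to w$ be a largest arrow of $v$, of size $t$, and let $s_1,\dots,s_k$ be the sizes of the other arrows into $w$. Remove $w$. The tail of the $i$-th arrow now has $s_i$ to spare. It takes over whole arrows of $v$ for as long as it can. If it is left with $\xi$ and the next arrow of $v$ has size $\tau>\xi$, then it sends $\xi$ to the head of that arrow, and the arrow shrinks to size $g^{-1}(g(\tau)-g(\xi))$.

The function $g^{-1}(a)+g^{-1}(b)-g^{-1}(a+b)$ increases in both variables. So, unless $v$ runs out of arrows, this step saves $v$ at least
\[
g^{-1}\bigl(g(s_i)+g(t)\bigr)-t .
\]
By concavity of $g^{-1}$ and $g(t)+\sum g(s_i)=x$, these savings add up to at least $g^{-1}(x)-t$. Thus $v$ has saved $g^{-1}(x)$ in total or has no arrows left.

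Doing this once for every sender gives an $(x,y-g^{-1}(x))$-system with $S$ senders and $R-S$ receivers. This is again a smaller counterexample.
\end{proof}

\begin{lemma}\label{l:tree}
Suppose that \eqref{e:euclid} stops after visiting $N$ pairs. Then there is a connected $(x,y)$-system with $S/R=\varrho(x,y)$ in which all capacities and demands are met exactly and no vertex has more than $N$ arrows.
\end{lemma}

\begin{proof}
If $x=g(y)$, take a single arrow of size $y$. If $x>g(y)$, take the system for $(x-g(y),y)$ and attach to each receiver a new sender by an arrow of size $y$. If $x<g(y)$, take the system for $(x,y-g^{-1}(x))$ and attach to each sender a new receiver by an arrow of size $g^{-1}(x)$.
\end{proof}

\section{Angles of Delaunay triangles}\label{s:triangles}

In this section we compare a general triangle with three isosceles ones.

\subsection{The defect of a corner}
We assign a \emph{size} $t\in[0,1]$ to each segment of length at least $2r$. Suppose first that the segment is the base of an isosceles triangle with legs $2r$ and apex angle at most $2\alpha$. Then we define $t$ so that the base angles are $(1-t/2)\alpha$ and the apex angle is $(1+g(t))\alpha$. Longer segments have size $1$.

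Consider a triangle with all sides at least $2r$. Let $A,B,C$ be its angles and $t_A,t_B,t_C$ the sizes of the opposite sides. The \emph{defect} $e_A$ is defined by
\begin{equation}\label{e:defect}
A/\alpha=1+g(t_A)-\tfrac12t_B-\tfrac12t_C+e_A ,
\end{equation}
and likewise $e_B$ and $e_C$. All three defects vanish if two sides have length $2r$ and the angle between them is at most $2\alpha$.

\begin{proposition}\label{p:triangle}
If a triangle has sides at least $2r$ and circumradius at most $2r$, then
\begin{equation}\label{e:L}
L\coloneqq w_Ae_A+w_Be_B+w_Ce_C\le0
\end{equation}
for all $w_A,w_B,w_C\in\{1,2\cos\alpha\}$. In particular, the sum of the positive defects is at most $\kappa$ times the absolute value of the sum of the negative ones.
\end{proposition}

\subsection{The ideal limit}
Put $\eps\coloneqq1/\sinh r$, and attach to a side of length $\ell$ the number $\lambda=\eps\sinh(\ell/2)\ge1$. The law of cosines gives
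\begin{equation}\label{e:tan}
\tan A=\eps\,\frac{\lambda_A}{\lambda_B\lambda_C}\cdot
\frac{\sqrt{1+4\eps^2T^2/(\lambda_A\lambda_B\lambda_C)^2}}{1+\eps^2(\lambda_B^2+\lambda_C^2-\lambda_A^2)/(2\lambda_B^2\lambda_C^2)},
\end{equation}
where $16T^2=4\lambda_B^2\lambda_C^2-(\lambda_B^2+\lambda_C^2-\lambda_A^2)^2$.

A chord with central angle $\theta$ in a circle of radius $s\le2r$ satisfies $\sinh(\ell/2)=\sinh s\,\sin(\theta/2)$. So the three numbers $\lambda$ are the sides of a Euclidean triangle of area $T$ and circumdiameter at most $2\cosh r=1/\sin(\alpha/2)$. The sines of its angles are at least $\sin(\alpha/2)$. Projecting two sides onto the third, we get
\begin{equation}\label{e:proj}
\lambda_A\le(\lambda_B+\lambda_C)\cos(\alpha/2).
\end{equation}

A side reaches size $1$ at $\lambda=2\cos(\alpha/2)$. We therefore rescale $[1,2\cos(\alpha/2)]$ affinely onto $[1,2]$, and divide larger values of $\lambda$ by $\cos(\alpha/2)$. Let $a,b,c$ be the rescaled values of $\lambda_A,\lambda_B,\lambda_C$, ordered so that $a\ge b\ge c\ge1$. By \eqref{e:proj} we have $a\le b+c$.

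Write $\bar a=\min(a,2)$, and similarly $\bar b,\bar c$. Apply \eqref{e:tan} to our triangle, to the three isosceles ones and to the equilateral one. This shows, uniformly in the triangle, that
\begin{equation}\label{e:limit}
e_A=e_A^0+O(\eps^2),\qquad e_A^0\coloneqq\frac a{bc}-\bar a-\frac1{\bar b}-\frac1{\bar c}+2,
\end{equation}
and similarly for $e_B,e_C$. It also shows that on each of the boxes $[1,2]^3$ and $[2,4]\times[1,2]^2$ the defects are given by real analytic functions of $(\eps^2,a,b,c)$, including at $\eps=0$.

\subsection{Proof of Proposition \ref{p:triangle}}
Let $L^0$ be the value of $L$ at $\eps=0$, where the weights are $1$ or $2$. Write $(a,b,c)=(1+x,1+y,1+z)$.

\emph{Case 1: $a\le2$.} Put $X=x/a$, $Y=y/b$ and $Z=z/c$. Using $x(1-Y)\ge Y$ and $z\ge Z$, we find
\begin{align*}
e_A^0&=YZ-x(Y+Z-YZ)\le-xY,\\
e_B^0&=XZ-y(X+Z-XZ)\le-X(Y-Z),\\
e_C^0&=XY-z(X+Y-XY)\le X(Y-Z).
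\end{align*}
Since $x-X=xX$, the weights $(1,1,2)$ give
\begin{equation}\label{e:special}
L^0\le-xXY-XZ\le-\tfrac14(x^2y+xz),
\end{equation}
and all other weights give
\begin{equation}\label{e:other}
L^0\le-XY\le-\tfrac14xy .
\end{equation}
The function $E\coloneqq(L-L^0)/\eps^2$ is uniformly bounded in $C^3$ on the cube and vanishes on the $x$-, $y$- and $z$-axes. So $E=O(xy+yz+zx)=O(xy)$, and \eqref{e:other} implies $L\le0$ for the other weights.

For the weights $(1,1,2\cos\alpha)$ we need an exact cancellation. Let $\partial_1,\partial_2$ be the derivatives with respect to the hyperbolic lengths $\ell_A,\ell_B$ of the sides opposite $A,B$. The law of cosines gives
\[
\partial_1A=\frac1{\sinh\ell_C\,\sin B},\qquad\partial_1C=-\frac{\cot B}{\sinh\ell_A}.
\]
At the equilateral triangle we have $\partial_2B=\delta\coloneqq1/(\sinh2r\,\sin\alpha)$, and hence
\[
\partial_1\partial_2A=\partial_1\partial_2B=-\delta^2\cot\alpha,\qquad\partial_1\partial_2C=\delta^2/\sin\alpha .
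\]
Thus $\partial_1\partial_2(A+B+2\cos\alpha\cdot C)=0$ there. Each term of \eqref{e:defect} involving a size depends on one side only, so $\partial_x\partial_yE(0)=0$. It follows that $E(x,y,0)=O(x^2y)$. Since $\partial_zE$ vanishes on the $z$-axis, we also have $E(x,y,z)-E(x,y,0)=O(xz)$. Now \eqref{e:special} implies $L\le0$.

\emph{Case 2: $b\le2\le a$.} For fixed $b,c$, the function $L^0$ is convex in $a\in[2,b+c]$. At $a=2$ we have $L^0\le-y/4$ by \eqref{e:special} and \eqref{e:other}. At $a=b+c$ we have $e_A^0=0$ and
\[
e_B^0=\frac32-b-\frac1{b+c}\le-y+\frac{y+z}4,\qquad e_C^0\le-z+\frac{y+z}4,
\]
which again gives $L^0\le-y/4$ for all weights. So this bound holds on the whole interval. The function $E$ is uniformly Lipschitz and vanishes at $(a,b,c)=(2,1,1)$. As $a-2\le y+z\le2y$, we get $E=O(y)$, and so $L\le0$.

\emph{Case 3: $b\ge2$.} Here
\begin{gather*}
e_A^0=\frac a{bc}-\frac12-\frac1{\bar c}\le0,\qquad
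e_B^0=\frac b{ac}-\frac12-\frac1{\bar c}\le-\frac12,\\
e_C^0=\frac c{ab}+1-\bar c\le\frac1{2a}.
\end{gather*}
If $a\ge\frac52$, then $L^0\le-\frac1{10}$. If $a\le\frac52$, then $e_A^0\le-\frac14$, and so $L^0\le-\frac14$. By \eqref{e:limit} we have $L\le0$ in both situations. \qed

\section{The optimal density}\label{s:density}

\subsection{The upper bound}

\begin{proposition}\label{p:upper}
Suppose that $r$ is not tight. A $2r$-separated set invariant under a torsion-free cocompact lattice has intensity at most $3/(\pi(d(r)-6))$.
\end{proposition}

\begin{proof}
By residual finiteness we may assume that the quotient surface has injectivity radius greater than $r$. Add points to the surface until the set is maximal. Its Delaunay cells are then convex polygons inscribed in circles of radius less than $2r$. Drawing diagonals, we get a triangulation of the surface to whose triangles Proposition \ref{p:triangle} applies. Let $V$ be its vertex set and $\bar d$ its mean degree. There are $\bar d|V|/3$ triangles, and their angles add up to $2\pi|V|$. So the area per vertex is
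\begin{equation}\label{e:GB}
\pi(\bar d-6)/3 .
\end{equation}

We build a network on $V$ with $j(v)=\deg(v)-m$. For each edge, of size $t$, with endpoints $v_1,v_2$ and opposite vertices $w_1,w_2$, draw arrows $v_1\to w_1$ and $v_2\to w_2$ of size $t$. Summing \eqref{e:defect} over the corners at $v$ gives
\[
j(v)+\sum_{\text{arrows into }v}g(t)-\sum_{\text{arrows out of }v}t+\sum_{\text{corners at }v}e=\gamma .
\]
Within each triangle, draw further arrows from the corners of negative defect to those of positive defect. By Proposition \ref{p:triangle} and $g(t)\ge\kappa t$, we can arrange that a corner with $e<0$ gives away at most $|e|$ and a corner with $e>0$ obtains at least $e$. Then \eqref{e:balance} holds, and Theorem \ref{t:network} gives $\bar d\ge d(r)$.
\end{proof}

\subsection{Tilings by triangles and rhombi}

\begin{proposition}\label{p:lower}
If $d(r)$ is admissible, then there is a periodic tiling by equilateral triangles and rhombi of side $2r$ whose vertex set is $2r$-separated and has intensity $3/(\pi(d(r)-6))$.
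\end{proposition}

\begin{proof}
At a tight radius take the regular triangulation. Otherwise the algorithm started at $(\gamma,1-\gamma)$ visits $N$ pairs, where $N+1$ is the sum of the partial quotients of $d(r)-m$. So $8N\le m$. Take the system of Lemma \ref{l:tree}, and set $\deg(v)=m+1$ for senders and $\deg(v)=m$ for receivers. We glue an orbifold with these vertices. To \emph{fold} a side means to glue it to itself by the half-turn about its midpoint.

For an arrow $v\to w$ of size $t$, take the isosceles triangle with legs $2r$ and apex angle $(1+g(t))\alpha$, and fold its base. Take also a quadrilateral made of two equilateral triangles. Glue two opposite sides of it to the two legs, in such a way that one free side has both ends at the apex. The result is an annulus with one cone point of angle $\pi$, bounded by two geodesic loops of length $2r$. The loop based at the apex has interior angle $(4+g(t))\alpha$, and we assign it to $w$. The other has interior angle $(5-t)\alpha$, and we assign it to $v$.

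Now let $v$ be a vertex with $n$ arrows, so $1\le n\le N$. Write $\deg(v)-5n$ for a sender, or $\deg(v)-4n$ for a receiver, as $3k+e$ with $e\in\{0,1,2\}$. Then $k\ge n$, because $8n\le m$. Take a strip of $k$ equilateral triangles, which has $k+2\ge n+e$ sides. Glue $n$ of its sides to the loops assigned to $v$. Close each of $e$ further sides with the quotient of an equilateral triangle by its rotation of order $3$. Fold the remaining sides.

All corners of the strip become a single point $v$. The total angle there is $(m+1-\sum t)\alpha$ for a sender and $(m+\sum g(t))\alpha$ for a receiver. Both equal $(m+\gamma)\alpha=2\pi$. So we have a closed connected hyperbolic surface with cone angles $\pi$ and $2\pi/3$ only. Such a surface is the quotient of $\Hy^2$ by a cocompact discrete group \cite[Chapter 13]{Ra}.

In $\Hy^2$ the isosceles triangles pair up to rhombi with angles in $[\alpha,2\alpha]$. Any two vertices of a tile are at least $2r$ apart. The distance $s$ from a vertex of a tile to a side not containing it satisfies
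\[
\sinh s\ge\sinh2r\,\sin\alpha=2\cos(\alpha/2)\sinh r>\sinh r .
\]
So the disc of radius $r$ about a vertex lies in the interior of the union of the tiles at that vertex, and these discs form a packing. The mean of $\deg$ is $m+S/(S+R)=d(r)$, and the area per vertex is given by \eqref{e:GB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\Lambda$ be stationary and $2r$-separated. Propositions \ref{p:closed} and \ref{p:upper} give $i(\Lambda)\le3/(\pi(d(r')-6))$ for all large $r'<r$ that are not tight. Letting $r'\to r$ and using Lemma \ref{l:cont}, we get the upper bound.

By Lemma \ref{l:cont} there is also an $r'\ge r$ with $d(r')=d^+(r)$. If $d(r)$ is admissible, we take $r'=r$. Proposition \ref{p:lower} at the radius $r'$ gives the remaining claims.
\end{proof}

\section{Sharpness of the linear programming bound}\label{s:lp}

Since $\cosh r\sim p/(2\pi)$, Theorem \ref{t:main} shows that $\triangle(r,\Hy^2)\to3/\pi$. By \eqref{e:LP}, Theorem \ref{t:lp} thus reduces to the construction of witness functions. We write $\widetilde h(w)=\int_0^\infty h(c)c^{w-1}dc$ for the Mellin transform and $\sigma_k$ for the divisor sums.

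\subsection{A quasimodular form}
Let $E_2,E_4,E_6$ be the Eisenstein series, $\Delta$ the discriminant, $q=e^{2\pi iz}$ and $D=q\,d/dq$. Set
\[
\phi\coloneqq-\frac{DE_4\cdot DE_6}{\Delta}=120960\,q+O(q^2),\qquad\psi(z)\coloneqq\phi(-1/z).
\]
Both functions are positive on the imaginary axis. Differentiating the transformation laws of $E_4$ and $E_6$ gives
\begin{equation}\label{e:psi}
\psi(z)=-\frac1\Delta\Bigl(zDE_4+\frac{4E_4}{2\pi i}\Bigr)\Bigl(zDE_6+\frac{6E_6}{2\pi i}\Bigr).
\end{equation}
In particular $\psi(z+1)-2\psi(z)+\psi(z-1)=2\phi(z)$. As in \cite{V}, define $F$ by
\begin{equation}\label{e:F}
\begin{split}
iF(c)={}&\int_{-1}^i\psi(z+1)e^{2\pi icz}dz+\int_1^i\psi(z-1)e^{2\pi icz}dz\\
&-2\int_0^i\psi(z)e^{2\pi icz}dz+2\int_i^{i\infty}\phi(z)e^{2\pi icz}dz ,
\end{split}
\end{equation}
where the paths follow the unit circle and the imaginary axis. Since $\phi=O(q)$, the function $F$ is analytic for $c>-1$, and it decays rapidly with all its derivatives as $c\to\infty$.

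\begin{lemma}\label{l:F}
The function $F$ is real, vanishes at the positive integers and is nonpositive on $[1,\infty)$. Moreover $F(0)=-288/\pi$.
\end{lemma}

\begin{proof}
For $c>1$, replace $2\phi$ in \eqref{e:F} by the second difference of $\psi$ and shift the contours. This gives
\[
F(c)=-4\sin^2(\pi c)\int_0^\infty\psi(it)e^{-2\pi ct}dt .
\]
By \eqref{e:psi} we have $\psi(it)=\frac6{\pi^2}e^{2\pi t}+\frac{288}\pi t+C+O(t^2e^{-2\pi t})$ as $t\to\infty$. So the integral continues meromorphically to $c>-1$, with a simple pole at $1$ and leading term $72/(\pi^3c^2)$ at $0$. The claims follow.
\end{proof}

\begin{lemma}\label{l:sign}
The real function $Y\mapsto\phi(\frac12+iY)$ on $(\frac12,\infty)$ has at most one zero and is negative for large $Y$.
\end{lemma}

\begin{proof}
Here $-\frac1{23}<q<0$. Consecutive coefficients of $DE_4=240\sum n\sigma_3(n)q^n$ have ratio at most $2^4\zeta(3)<23$. So this series is alternating with decreasing terms, and $DE_4<0$. For $Y\ge\sqrt3/2$ we have $|q|<\frac1{200}$, and the same argument with $2^6\zeta(5)<200$ gives $DE_6>0$.

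On $\frac12<Y<\sqrt3/2$ the function $E_4$ has no zero. At a zero of $DE_6$, Ramanujan's identities
\[
12DE_2=E_2^2-E_4,\quad3DE_4=E_2E_4-E_6,\quad2DE_6=E_2E_6-E_4^2
\]
yield $D^2E_6=-\frac78E_4\,DE_4$. Hence the derivative of $DE_6$ has the same nonzero sign at all its zeros in this interval, so there is at most one of them.
\end{proof}

\begin{proposition}\label{p:H}
We have $\widetilde F(w)=(2\pi)^{-w}\Gamma(w)H(w)$ with $H$ entire, $H(1)=0$, and $H(1+s)/s>0$ for all $s\in i\R\cup[0,1]$.
\end{proposition}

\begin{proof}
Taking Mellin transforms in \eqref{e:F} shows that $iH(w)$ is given by the same integrals with $(z/i)^{-w}$ in place of $e^{2\pi icz}$. In particular $H(0)=F(0)$. Parametrize the arcs by $z=ie^{\pm i\theta}$ and put $\Psi(\theta)=-\phi(\frac12+\frac i2\tan(\frac\pi4+\frac\theta2))$. Then
\[
H(1+s)=2\int_0^{\pi/2}\Psi(\theta)\sin(s\theta)\,d\theta-4\int_1^\infty\phi(it)\sinh(s\log t)\frac{dt}t .
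\]
This is odd in $s$, so $H(2)=-H(0)>0$. As $\phi(it)>0$, it follows that $\int\Psi\sin\theta\,d\theta>0$.

Let $s\in i\R\cup[0,1]$. The function $K(\theta)=\sin(s\theta)/(s\sin\theta)$ is nondecreasing and at least $1$ on $[0,\pi/2]$. By Lemma \ref{l:sign} there is a $\theta_0$ with $(\theta-\theta_0)\Psi(\theta)\ge0$. Therefore
\[
\int\Psi\,\frac{\sin s\theta}s\,d\theta\ \ge\ K(\theta_0)\int\Psi\sin\theta\,d\theta\ \ge\ \int\Psi\sin\theta\,d\theta .
\]
Also $\sinh(s\log t)/s\le\sinh(\log t)$ for $t\ge1$. Thus $H(1+s)/s\ge H(2)$.
\end{proof}

\subsection{The limiting profile}
The functional equation of $\zeta$ gives
\[
\omega(y)\coloneqq\Bigl|\frac{\zeta(iy)}{\zeta(1+iy)}\Bigr|=\sqrt{\frac{y\tanh(\pi y/2)}{2\pi}} .
\]
We set $\mathcal N(h)\coloneqq\frac1{2\pi}\int_\R|\widetilde h(1+iy)|\,\omega(y)\,dy$.

\begin{proposition}\label{p:h}
For every $\eta>0$ there is a real $h\in C_c^\infty(0,\infty)$ such that
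\begin{enumerate}[(i)]
\item $h\le0$ on $[1,\infty)$,
\item $\widetilde h(1)=0$, and $\widetilde h(1+s)/s>0$ for $s\in[0,1]$,
\item $\mathcal N(h)\le(6/\pi^2+\eta)\,\widetilde h(2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h_0(c)=\sum_{k\ge1}\sigma_0(k)F(kc)$. This function satisfies (i), and its Mellin transform continues to $\widetilde h_0=\zeta^2\widetilde F$. By Proposition \ref{p:H}, $\widetilde h_0$ is positive on $(1,2]$ and has a simple pole at $1$, with residue $A>0$.

Put $Z(w)=\pi^{-w/2}\Gamma(w/2)\zeta(w)$. The duplication formula and the functional equation give
\[
G(w)\coloneqq\widetilde F(w)\zeta(w)\zeta(w-1)=\frac{w-1}{4\pi}H(w)Z(w)Z(2-w).
\]
So $G$ is regular and nonpositive on the line $\operatorname{Re}w=1$. Apply Mellin inversion to $\sum\sigma_1(n)F(n)=0$ and move the contour to this line. We get
\[
0=\zeta(2)\widetilde F(2)+\frac1{2\pi}\int_\R G(1+iy)\,dy=\frac{\widetilde h_0(2)}{\zeta(2)}-\mathcal N(h_0).
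\]
Thus $h_0$ satisfies (iii) with equality for $\eta=0$. It remains to truncate it.

Let $\chi$ be a smooth probability density supported in $[1,2]$, and put $\mathcal L(s)=\int\chi(v)e^{-sv}dv$. Set
\[
h_1(c)=h_0(c)\int_{|\log c|/T}^\infty\chi(v)\,dv .
\]
By Mellin inversion, $ch_0(c)-A$ and all its derivatives in $\log c$ are $O(c^{1/2})$ as $c\to0$. Hence, as $T\to\infty$,
\[
\widetilde h_1(1+s)=\widetilde h_0(1+s)-\frac As\mathcal L(Ts)+\frac{o(1)}{(1+|s|)^2}
\]
uniformly for $0\le\operatorname{Re}s\le1$. Since $\omega(y)=O(\min(|y|,|y|^{1/2}))$, it follows that $\mathcal N(h_1)\to\mathcal N(h_0)$ and $\widetilde h_1(2)\to\widetilde h_0(2)$. For $s\in[0,1]$ we get $\widetilde h_1(1+s)\ge\frac A2\min(T,1/s)-O(1)$, and $\widetilde h_1\to\widetilde h_0$ uniformly on compact subsets of $(1,2]$. So $\widetilde h_1>0$ on $[1,2]$ for large $T$. Fix such a $T$ and put
\[
h(c)=h_1(c)-\frac{\widetilde h_1(1)}{cU}\,\chi\Bigl(-\frac{\log c}U\Bigr).
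\]
Then $h$ satisfies (i), and $\widetilde h(1+s)=\widetilde h_1(1+s)-\widetilde h_1(1)\mathcal L(Us)$. Since $\mathcal L(Us)\le e^{-Us}$ for $s\ge0$, condition (ii) holds once $U>\max_{[1,2]}|(\log\widetilde h_1)'|$. As $U\to\infty$ we have $\mathcal N(h)\to\mathcal N(h_1)$ and $\widetilde h(2)\to\widetilde h_1(2)$, which gives (iii).
\end{proof}

\subsection{Witness functions}
We regard a radial function $f$ as a function of $x=2\cosh\dist(\cdot,x_0)$, and use the following standard facts \cite[Chapter 1]{I}, \cite[Chapter IV]{He}. The Abel transform
\[
\mathcal Af(u)=\int_0^\infty f(2\cosh u+t)\,t^{-1/2}dt
\]
is a bijection from the smooth radial functions supported in the ball of radius $\ell$ onto the smooth even functions supported in $[-\ell,\ell]$. Moreover
\[
\widehat f(\lambda)=\int_\R\mathcal Af(u)e^{i\lambda u}du,\qquad f(x_0)=\frac1{4\pi}\int_\R\widehat f(\lambda)\,\lambda\tanh(\pi\lambda)\,d\lambda .
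\]

We also need majorants. Fix the Fourier transform $\Theta$ of a real even function in $C_c^\infty(-1,1)$ such that $\Theta\ge0$ on $\R$ and $\Theta\ge1$ on $[-1,1]$. For a rapidly decreasing function $\mu$ on $\R$ put $\|\mu\|=\sup(1+|\lambda|)^4|\mu(\lambda)|$ and
\[
\mu^\sharp(\lambda)=\sum_{n\ge1}\Theta(\lambda/n)\sup_{|t|\ge n-1}|\mu(t)| .
\]
Then $\mu^\sharp\ge|\mu|$ on $\R$, and $\mu^\sharp$ is the Fourier transform of a smooth even function supported in $[-1,1]$. Both $\int\mu^\sharp|\lambda|\,d\lambda$ and the values of $\mu^\sharp$ on $i[-\frac12,\frac12]$ are $O(\|\mu\|)$.

\begin{proof}[Proof of Theorem \ref{t:lp}]
Take $h$ from Proposition \ref{p:h}. Put $X=2\cosh2r$ and
\[
f_1(x)=X^{-1/2}h\bigl(\sqrt{x/X}\bigr),\qquad Q(\xi)=\int_0^\infty h\bigl(\sqrt{\xi+t}\bigr)t^{-1/2}dt .
\]
For large $r$ the function $f_1$ vanishes near $x_0$ and satisfies (W1). The function $Q$ is smooth and compactly supported on $[0,\infty)$, with $Q(0)=2\widetilde h(1)=0$. In terms of the beta function,
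\[
\widetilde Q(s)=2B(s,\tfrac12)\,\widetilde h(1+2s).
\]
This is holomorphic for $|\operatorname{Re}s|<1$ and positive on $[0,\frac12]$.

We have $\mathcal Af_1(u)=Q((e^u+e^{-u})/X)$. Its difference from $Q(e^u/X)+Q(e^{-u}/X)$ is $O(e^{-|u|}/X)$, and so is each derivative of this difference. Hence, for $|\operatorname{Im}\lambda|\le\frac12$,
\begin{equation}\label{e:f1}
\widehat f_1(\lambda)=X^{i\lambda}\widetilde Q(i\lambda)+X^{-i\lambda}\widetilde Q(-i\lambda)+\mathcal E_X(\lambda),
\end{equation}
where $\mathcal E_X(\lambda)=O_k(X^{-1}(1+|\lambda|)^{-k})$ for every $k$.

Let $\mu(\lambda)=2|\widetilde Q(i\lambda)|$ on $\R$, and let $\eta'>0$. Convolving $\mu$ with a suitable approximate identity, we find a real function $M$ with $\|M-\mu\|\le\eta'$ which is the Fourier transform of an even function in $C_c^\infty(\R)$. Define $f_0$ by
\[
\widehat f_0=M+(M-\mu)^\sharp+\mathcal E_X^\sharp ,
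\]
and put $f=f_0+f_1$. The support of $f_0$ is bounded independently of $r$, so $f$ satisfies (W1) for large $r$.

By \eqref{e:f1} we have $\widehat f\ge0$ on $\R$. For $0\le\nu\le\frac12$,
\[
\widehat f(i\nu)=\bigl(M+(M-\mu)^\sharp\bigr)(i\nu)+X^\nu\widetilde Q(\nu)+X^{-\nu}\widetilde Q(-\nu)+O(X^{-1}).
\]
There is a $\nu_0>0$, independent of $r$, such that the first and third terms are positive for $\nu\le\nu_0$. The second term is bounded below by a positive constant, and for $\nu\ge\nu_0$ it dominates all the others as $r\to\infty$. Thus (W2) holds for large $r$.

Finally $\widehat f(i/2)\sim2\pi\widetilde h(2)X^{1/2}$ and $2\pi(\cosh r-1)\sim\pi X^{1/2}$. Using $|B(i\lambda,\frac12)|^2=\pi/(\lambda\tanh\pi\lambda)$, we get
\begin{align*}
f(x_0)&=\frac1{4\pi}\int_\R\mu(\lambda)\,\lambda\tanh(\pi\lambda)\,d\lambda+O(\eta')+o(1)\\
&=\pi\,\mathcal N(h)+O(\eta')+o(1).
\end{align*}
Letting $r\to\infty$ and then $\eta'\to0$, we obtain
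\[
\limsup_{r\to\infty}\LP(r)\le\frac\pi2\cdot\frac{\mathcal N(h)}{\widetilde h(2)}\le\frac3\pi+\frac{\pi\eta}2 .
\]
Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
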